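\documentclass[11pt,leqno]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\def\FF {{\mathbb F}}
\def\KK {{\mathbb K}}
\def\PP {{\mathbb P}}
\def\QQ {{\mathbb Q}}
\def\RR {{\mathbb R}}
\def\ZZ {{\mathbb Z}}
\def\mc {\mathcal}
\def\Hom {\mathrm{Hom}}
\def\Aut {\mathrm{Aut}}
\def\Ext {\mathrm{Ext}}
\def\Map {\mathrm{Map}}
\def\Fun {\mathrm{Fun}}
\def\Loc {\mathrm{Loc}}
\def\Hall {\mathrm{Hall}}
\def\Skein {\mathrm{Skein}}
\def\Cone {\mathrm{Cone}}
\def\oM {\overline{\mathcal M}}
\def\oN {\overline{\mathcal N}}
\def\oX {\overline{\mathcal X}}
\def\oZ {\overline{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

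\begin{document}

\title{Skein algebras of Legendrian surfaces and Hall algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the skein algebra of graded Legendrian surfaces in $T^*S\times\RR$ for every closed surface $S$, the skein relations being the local relations satisfied by counts of sheaves over a finite field.
Over $\FF_2$ it is the entire Hall algebra of the Fukaya category of $T^*S$.
In general it is a product of invariant subalgebras of Hall algebras, one for each twist of this category by a gerbe and by automorphisms of the field.
We also show that no skein algorithm for surfaces works uniformly in the field, and that the isomorphism fails for Legendrian threefolds.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Given an exact symplectic manifold $W$, there are two ways to build an algebra from the Legendrian submanifolds of $W\times\RR$.
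\begin{enumerate}[1)]
\item Impose local linear relations between them, which gives a skein algebra.
\item Count the objects of the Fukaya category of $W$ which they support, which gives elements of a Hall algebra.
\end{enumerate}
For $\dim W=2$, Haiden~\cite{haiden} constructed a homomorphism from 1) to 2).
He proposed that ``Skein $=$ Hall'' should hold in higher dimensions too, and raised the problem of whether the relations among Legendrians in the Hall algebra are generated by local ones~\cite[Section 1.4.3]{haiden}.
We solve this problem, and determine the image of the homomorphism, for Legendrian surfaces when $W$ is a cotangent bundle.

Several earlier works concern parts of this picture.
Treumann--Zaslow~\cite{tz} and Casals--Zaslow~\cite{cz} describe the sheaves along a class of Legendrian surfaces, the weaves, by configurations of flags.
Pan--Rutherford~\cite{pr} prove that every graded $\FF_2$-valued augmentation of a Legendrian link in $\RR^3$ extends over some Legendrian surface.
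Most recently, Rutherford--Sullivan~\cite{rs} found explicit skein relations for the augmentation numbers of Legendrian surfaces.

\subsection{Two algebras from Legendrian surfaces}

\subsubsection*{The Fukaya category and its Hall algebra}

Let $S$ be a closed connected surface and $\KK=\FF_q$.
Following~\cite{nz,nadler}, our model for the compact Fukaya category of $T^*S$ is the category $\Loc(S)$ of complexes of sheaves on $S$ whose cohomology is locally constant of finite total rank.
Its derived Hall algebra~\cite{toen} has a $\QQ$-basis of isomorphism classes of objects.
In the conventions of~\cite{haiden} the product is
\begin{equation}\label{hall_product}
[A]\cdot[C]=\prod_{i\geq 0}\left|\Ext^{-i}(C,A)\right|^{(-1)^{i+1}}\sum_{f\in\Ext^1(C,A)}\left[\Cone(C[-1]\xrightarrow{f}A)\right].
\end{equation}

A \textit{link} is a compact graded Legendrian surface $L$ embedded in $J^1S=T^*S\times\RR$.
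It has a space $\mc M(L)$ of \textit{simple sheaves} $F$ on $S\times\RR$, and restricting to a large value of the last coordinate gives an object $F_\infty$ of $\Loc(S)$.
Simple sheaves take the place of rank one local systems with Maurer--Cartan element, to which they are equivalent for curves in $\RR^3$~\cite{nrssz}.
We work with sheaves throughout and use no Floer theory.
The element of the Hall algebra assigned to $L$ is
\[
\Phi(L):=\sum_{F\in\pi_0\mc M(L)}|\Aut(F)|^{-1}\prod_{i\geq 1}\left|\Ext^{-i}(F,F)\right|^{(-1)^{i+1}}[F_\infty].
\]

\subsubsection*{Skein modules}

Let $K$ be a link over a disk $D$ with boundary $\Lambda\subset J^1\partial D$.
A simple sheaf along $K$ interacts with its surroundings through its restriction to $\partial D\times\RR$ and through the local system $F_\infty$ on $D$.
These form a point of a space $\mc N(D,\Lambda)$, and counting the sheaves over each point gives a function $Z_K$ on $\mc N(D,\Lambda)$.
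A \textit{local relation} is a combination $\sum c_iL_i$ of links which agree outside a disk $D\subset S$ and whose parts $K_i$ over $D$ satisfy $\sum c_iZ_{K_i}=0$.
The algebra $\Skein(S)$ is the $\QQ$-span of isotopy classes of links modulo local relations, with product given by stacking.
One dimension lower, the local relations in this sense are generated by the three skein relations of~\cite{haiden}, as follows from~\cite{flags}.

\subsection{Main result}

The map $\Phi$ cannot be bijective for all $q$.
Its image is invariant under the group $\Gamma$ of automorphisms of $\KK$ and under tensoring with rank one local systems.
Moreover, local relations continue to hold if sheaves are twisted by these symmetries.
A \textit{twist} $\alpha$ consists of a local system of fields isomorphic to $\KK$ on $S$ together with a gerbe for its sheaf of units.
There are finitely many twists up to isomorphism.
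Each has a finite symmetry group $\Aut(\alpha)$, a category $\Loc^\alpha(S)$, and a homomorphism $\Phi_\alpha$, see Subsection~\ref{subsec_twists}.
We show that twists and their symmetries account for the entire difference between the two algebras.

\begin{theorem}\label{thm_main}
For every closed connected surface $S$ and finite field $\KK$, the maps $\Phi_\alpha$ define an isomorphism of algebras
\[
\Skein(S)\xrightarrow{\ \sim\ }\prod_{[\alpha]}\Hall(\Loc^\alpha(S))^{\Aut(\alpha)}.
\]
In particular:
\begin{enumerate}[1)]
\item If $\KK=\FF_2$, then $\Phi:\Skein(S)\to\Hall(\Loc(S))$ is an isomorphism.
\item For any $\KK$, the image of $\Phi$ is the subalgebra of invariants of $H^1(S;\KK^\times)\rtimes\Gamma$.
\item A relation between links follows from local relations if and only if it holds in the Hall algebra of every twist.
\end{enumerate}
\end{theorem}

See Theorem~\ref{thm_gluing} in the main text, which includes surfaces with boundary.
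The corresponding statement for curves is false: for $T^*S^1$ the basis found in~\cite{haiden} spans a proper subalgebra of the Hall algebra even when $q=2$.

The main step is the case of a disk, which computes the quotient by the local relations for any boundary condition.

\begin{theorem}\label{thm_intro_disk}
For every graded Legendrian link $\Lambda\subset J^1S^1$, the functions $Z_K$ with $\partial K=\Lambda$ span the space of all $\Gamma$-invariant functions on $\pi_0\mc N(D,\Lambda)$.
\end{theorem}

This is Theorem~\ref{thm_disk} in the main text.
The sheaf-theoretic analog of the theorem of Pan--Rutherford says that each point lies in the support of some $Z_K$.
We need the stronger fact that surfaces separate any two points which are not Galois conjugate.
For this we use linear combinations of surfaces to impose incidence conditions on flags, show that the conditions need not be arranged in a planar pattern, and then apply the fundamental theorem of projective geometry.

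The local relations are defined here as a kernel, and one would like a short list of generators, as for curves.
The next result limits what such a list can achieve.
Write $|\mc M(L)|_q$ for the homotopy cardinality of $\mc M(L)$ over $\FF_q$.

\begin{theorem}\label{thm_universal}
For every scheme $X$ of finite type over $\ZZ$ there are closed graded Legendrian surfaces $L_1,\ldots,L_r\subset\RR^5$ and elements $c_i\in\ZZ[t^{\pm1},(t^2-1)^{-1},(t^3-1)^{-1}]$ such that
\[
|X(\FF_q)|=\sum_ic_i(q)\,|\mc M(L_i)|_q\qquad\text{for all prime powers }q.
\]
\end{theorem}

Taking $X=\mathrm{Spec}\,\FF_2$, we find a surface whose count is not a rational function of $q^{1/2}$.
Hence no system of relations with coefficients in $\QQ(q^{1/2})$, valid for all $q$, reduces every closed surface in $\RR^5$ to a multiple of the empty one.
Rutherford--Sullivan~\cite{rs} ask whether augmentation numbers are rational functions of $q^{1/2}$, and this answers the version of their question for sheaves.

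Finally, Theorem~\ref{thm_main} does not extend to the next dimension.

\begin{theorem}\label{thm_three}
Let $q$ be a prime such that $q+1$ has a prime factor $\ell\geq5$, for example $q=13$.
Then the analog of the map in Theorem~\ref{thm_main} is not surjective for a lens space $S^3/(\ZZ/\ell)$ and not injective for $S^2\times S^1$.
\end{theorem}

The obstruction lies in $K_3(\FF_q)$.
The use of algebraic $K$-theory to study Legendrians goes back to Eliashberg--Gromov~\cite{eg}, see also \'Alvarez-Gavela--Igusa~\cite{agi}.

\subsection{Further directions}

We treat only cotangent bundles.
Since the gluing argument is quite formal, we expect Theorem~\ref{thm_main} to extend to Weinstein four-manifolds.
We also leave open whether, for one fixed $q$, the local relations are generated by those involving a bounded number of sheets.
Theorem~\ref{thm_universal} does not exclude this.

\subsection{Outline}

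Section~\ref{sec_sheaves} sets up simple sheaves, skein modules, and twists.
The disk is treated in Section~\ref{sec_disk}, and Section~\ref{sec_gluing} passes from there to arbitrary surfaces.
Theorems~\ref{thm_universal} and~\ref{thm_three} are proved in Section~\ref{sec_limits}.

\section{Sheaves and skein modules}
\label{sec_sheaves}

We first recall what we need about sheaves along Legendrians.
In Subsection~\ref{subsec_counting} we count them, define skein modules, and check that $\Phi$ is a homomorphism.
Twists are introduced in Subsection~\ref{subsec_twists}.

\subsection{Setup and conventions}

Fix $\KK=\FF_q$ and let $\Gamma=\Aut(\KK)$.
By a space we mean an $\infty$-groupoid, and all fibers, fiber products, and quotients are taken in the homotopy sense.
A map of spaces is an \textbf{embedding} if it is an equivalence onto a union of components.
Embeddings are stable under base change.

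Let $M$ be a compact manifold and $z$ the last coordinate on $M\times\RR$.
A \textbf{link} over $M$ is a compact embedded Legendrian $L\subset J^1M$ with a grading, which is a product over a collar of $\partial M$.
The grading assigns an integer \textbf{degree} to each sheet of the front in $M\times\RR$, so that at a cusp the degree of the lower sheet exceeds that of the upper sheet by one.
Isotopies fix the boundary, and links are taken to be generic when convenient.
A \textbf{tangle} is a link over an interval, and a \textbf{braid} is a link without cusps over an interval or a circle.

A \textbf{simple sheaf} along $L$ is a complex of sheaves $F$ on $M\times\RR$ with the following properties, cf.~\cite{stz}.
It vanishes for $z\ll0$, its singular support away from the zero section lies in the downward conormal of the front, and at a smooth point of the front of degree $j$ the map from the stalk below to the stalk above has cone $\KK[-j]$.
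For the graph of a function $f$ an example is $\KK_{\{z>f\}}[-j]$.
Let $\mc M(L)$ be the space of simple sheaves and $\mc X(M)$ the space of objects of $\Loc(M)$, which we call local systems.
Restriction to $z\gg0$ is a map $\mc M(L)\to\mc X(M)$, $F\mapsto F_\infty$.

We use three standard facts.
\begin{enumerate}[1)]
\item
An isotopy induces an equivalence of the spaces $\mc M(L)$ which preserves $F_\infty$ and the restriction to the boundary.
A simple sheaf along the trace of an isotopy is equivalent to one along either end~\cite{gks}.
\item
If $L$ is a product near a hypersurface, with slice $T$, then a simple sheaf along $L$ is a simple sheaf along the cut link together with an isomorphism of its two restrictions to $T$.
Any link can be isotoped to this form near a given two-sided hypersurface, since a generic slice is embedded and the nearby slices form an isotopy.
\item
Along the tangle consisting of a single crossing, a simple sheaf is the direct sum of the sheaves of the two strands, and there are no morphisms between these.
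Along a single cusp it is a shifted rank one constant sheaf on the region between the two strands~\cite[Section 3]{stz}.
Thus $\mc M$ is $(B\KK^\times)^2$ and $B\KK^\times$ respectively.
\end{enumerate}

A link is a \textbf{stack} of $L_1$ and $L_2$ if it is their union and $L_2$ lies entirely above $L_1$.

\begin{lemma}\label{lem_stack}
Let $L$ be a stack of $L_1$ and $L_2$.
For $F_i\in\mc M(L_i)$ we have
\[
R\Hom(F_1,F_2)=0,\qquad R\Hom(F_2,F_1)=R\Hom(F_{2,\infty},F_{1,\infty}).
\]
The space $\mc M(L)$ is the space of triples $(F_1,F_2,\delta:F_{2,\infty}\to F_{1,\infty}[1])$, and $F_\infty$ is the extension classified by $\delta$.
\end{lemma}

\begin{proof}
Suppose the two links are separated by $z=0$ and let $p:M\times\RR\to M$ be the projection.
The microlocal Morse lemma~\cite[Section 5.4]{ks} gives $p_*F_2=0$ and $p_!F_2=F_{2,\infty}[-1]$.
Near the support of $F_2$ we have $F_1=p^*F_{1,\infty}=p^!F_{1,\infty}[-1]$, so the first claim follows by adjunction.

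Given $F\in\mc M(L)$, let $F_1$ agree with $F$ for $z\leq0$ and be independent of $z$ for $z\geq0$.
By the same lemma, sections of $F$ at $z=0$ extend uniquely upward.
This gives a canonical map $F_1\to F$, whose cone is a simple sheaf along $L_2$.
Conversely, any extension of $F_2$ by $F_1$ is simple along $L$.
\end{proof}

\subsection{Homotopy cardinality and skein relations}
\label{subsec_counting}

Let $X$ be a space each of whose components has finitely many nontrivial homotopy groups, all of them finite.
The weight of a component is $\mu(x):=\prod_{i\geq1}|\pi_i(X,x)|^{(-1)^i}$.
If $\pi_0X$ is finite, the \textbf{homotopy cardinality} $|X|$ is the sum of the weights~\cite{bd}.
Let $\Fun(X)$ be the space of finitely supported functions $\pi_0X\to\QQ$.
For $f:X\to Y$ we write $f_!$ for summation over the fibers of $f$ with respect to their weights.
This operation is functorial and commutes with base change.

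For a link $\Lambda$ over $\partial M$ put
\[
\mc N(M,\Lambda):=\mc M(\Lambda)\times_{\mc X(\partial M)}\mc X(M).
\]
If $\partial L=\Lambda$, there is a restriction map $\mathrm{res}:\mc M(L)\to\mc N(M,\Lambda)$, and we define
\[
Z_L:=\mathrm{res}_!(1)\in\Fun(\mc N(M,\Lambda)).
\]
The finiteness conditions hold because simple sheaves along $L$ are constructible for a fixed finite triangulation and have stalks of bounded dimension and amplitude.
If $M$ is closed, then $\Phi(L)=\sum_EZ_L(E)\mu(E)[E]$.

\begin{lemma}\label{lem_subst}
Suppose that over a disk $D\subset M$ the link $L$ is a stack of $L_1,K,L_2$, where $L_1$ and $L_2$ may be empty.
There are maps $\mc N(D,\partial K)\xleftarrow{u}\mc R\xrightarrow{v}\mc N(M,\partial L)$, depending on $K$ only through $\partial K$, such that
\[
\mc M(L)=\mc M(K)\times_{\mc N(D,\partial K)}\mc R,\qquad Z_L=v_!u^*Z_K.
\]
The same holds for several disjoint disks at once.
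\end{lemma}

\begin{proof}
A simple sheaf along $L$ consists of simple sheaves along $K$, $L_1$, $L_2$, and the part of $L$ outside $D$, together with extension data over $D$ and gluing data over $\partial D$.
By Lemma~\ref{lem_stack}, these data involve the sheaf along $K$ only through its image in $\mc N(D,\partial K)$.
Let $\mc R$ parametrize a point of $\mc N(D,\partial K)$ together with all the remaining data.
The formula for $Z_L$ is base change.
\end{proof}

The \textbf{skein module} $\Skein(M,\Lambda)$ is the $\QQ$-span of isotopy classes of links with boundary $\Lambda$, modulo the combinations $\sum c_iL_i$ in which the $L_i$ agree outside a disk $D\subset M$ and $\sum c_iZ_{L_i|_D}=0$.
Here $D$ has the dimension of $M$ and the links are products near $\partial D$.
By Lemma~\ref{lem_subst}, $L\mapsto Z_L$ descends to the skein module.

\begin{prop}\label{prop_hom}
For closed $M$, stacking makes $\Skein(M)$ an algebra and $\Phi$ a homomorphism.
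\end{prop}

\begin{proof}
Lemma~\ref{lem_subst}, applied over $D$, shows that a local relation remains one after stacking with any link.
By Lemma~\ref{lem_stack}, the fiber of $\mc M(L_1L_2)\to\mc M(L_1)\times\mc M(L_2)$ is the space $\Map(C,A[1])$, where $A=F_{1,\infty}$ and $C=F_{2,\infty}$.
Its components are indexed by $\Ext^1(C,A)$, and each has weight equal to the prefactor in~\eqref{hall_product}.
\end{proof}

\subsection{Twists}
\label{subsec_twists}

Let $\mc G$ be the $2$-group of invertible $\KK$-$\KK$-bimodules, so that $\pi_0\mc G=\Gamma$ and $\pi_1\mc G=\KK^\times$.
It acts on complexes of sheaves by tensor product, and the action preserves simple sheaves and local systems.
A \textbf{twist} on $M$ is a map $\alpha:M\to B\mc G$, and we put
\[
\Aut(\alpha):=\pi_1(\Map(M,B\mc G),\alpha).
\]
For the trivial twist on a connected $M$ this group is $H^1(M;\KK^\times)\rtimes\Gamma$.
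Gluing the local categories of sheaves by means of $\alpha$ gives twisted simple sheaves and the category $\Loc^\alpha(M)$.
The preceding discussion applies to them unchanged and gives homomorphisms $\Phi_\alpha$.

It is convenient to treat all twists at once.
Let $\oM(L)$, $\oX(M)$, and $\oN(M,\Lambda)$ be the spaces defined as before, with a twist included in the data, and let $\oZ_L\in\Fun(\oN(M,\Lambda))$ be the resulting function.
Over a contractible base these spaces are the quotients of the untwisted ones by $\mc G$.
In particular,
\begin{equation}\label{twisted_disk}
\Fun(\oN(D,\Lambda))=\Fun(\mc N(D,\Lambda))^\Gamma,\qquad \oZ_K=Z_K.
\end{equation}
The twisted form of Lemma~\ref{lem_subst} therefore shows that $\oZ$ and the $\Phi_\alpha$ are defined on the same skein module $\Skein(M,\Lambda)$.

\section{The disk}
\label{sec_disk}

In this section $D$ is two-dimensional and we write $\mc N(\Lambda):=\mc N(D,\Lambda)$.
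Call a point of $\mc N(\Lambda)$ \textbf{definable} if the characteristic function of its $\Gamma$-orbit in $\pi_0\mc N(\Lambda)$ is a linear combination of functions $Z_K$.

\begin{theorem}\label{thm_disk}
For every link $\Lambda$ over $\partial D$, every point of $\mc N(\Lambda)$ is definable.
\end{theorem}

The first two subsections reduce the theorem to a statement about flags in the terms of a fixed complex.
Subsections~\ref{subsec_probe} and~\ref{subsec_networks} build combinations of surfaces which impose incidence conditions on such flags.
Subsection~\ref{subsec_crossing} shows that these conditions suffice.

\subsection{Reductions}

A \textbf{reduction} from $\Lambda'$ to $\Lambda$ is a link $W$ over an annulus, with inner boundary $\Lambda'$ and outer boundary $\Lambda$, such that $\mc M(W)\to\mc M(\Lambda')$ is an embedding.
It defines a $\Gamma$-equivariant map $r$ from a union of components of $\mc N(\Lambda')$ to $\mc N(\Lambda)$, and we say that $y$ \textbf{reduces} to $r(y)$.
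Reductions can be composed.

Attaching $W$ to a link $K$ with boundary $\Lambda'$ replaces $Z_K$ by $r_!Z_K$.
If $y$ is in the domain of $r$, then $r_!$ sends the characteristic function of its orbit to a positive multiple of that of the orbit of $r(y)$.
Thus a definable point reduces only to definable points.

Let $t$ be a tangle with one cusp or crossing and any number of horizontal strands above and below it.
We call an end of $t$ \textbf{dominant} in two cases.
For a cusp, it is the end with more strands.
For a crossing of strands of different degrees, it is the end at which the strand of larger degree is the lower one.

\begin{lemma}\label{lem_moves}
Let $a$ be the dominant end of $t$ and $b$ the other end.
Then $\mc M(t)\to\mc M(a)$ is an embedding.
Moreover, the following moves are realized by reductions:
\begin{enumerate}[1)]
\item isotopies,
\item replacing $a\times[0,1]$ by two copies of $t$ glued along $b$,
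\item replacing two copies of $t$ glued along $a$ by $b\times[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_stack} we may omit the horizontal strands in the first claim.
Then $a$ has an upper point of degree $j$ and a lower point of degree $j'>j$.
A sheaf along $a$ consists of two lines and a point of $\Map(\KK[-j],\KK[1-j'])$, which is the discrete set $\KK$ if $j'=j+1$ and is $\{0\}$ otherwise.
A cusp selects the nonzero elements and a crossing selects zero.

For 1) use the trace of the isotopy.
For 2) and 3) use the surface $t\times[0,1]$, with its boundary divided into the two given tangles, and extend it by a product over the rest of the annulus.
The restriction map is then a base change of $\mc M(t)\to\mc M(a)$ in case 2).
In case 3) it is a base change of the diagonal $\mc M(t)\to\mc M(t)\times_{\mc M(a)}\mc M(t)$, which is an equivalence.
\end{proof}

For a cusp, move 2) \textbf{cuts} a pair of adjacent strands and move 3) removes a small unknot.

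\subsection{Galleries of flags}

A \textbf{flag} in a finite-dimensional complex $C$ is a complete flag of subcomplexes.
A \textbf{gallery} is a sequence of flags in which consecutive members differ in exactly one step.
It determines a graded braid, its \textbf{type}, and a simple sheaf along this braid which is a subsheaf of the constant sheaf $C$.
A closed gallery therefore determines a point of $\mc N(\Lambda)$, where $\Lambda$ is its type.

Every simple sheaf along a braid over an interval comes from a gallery.
Indeed, by Lemma~\ref{lem_stack} a sheaf over a point is a complex with a flag, and an equivalence of two such sheaves is represented by a flag-preserving isomorphism.
The same lemma and the local model show that a sheaf along one crossing is a complex with two adjacent flags, and we glue these complexes one after the other.

A \textbf{bar} is an acyclic complex of dimension two.
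A complex is \textbf{large} if it is concentrated in degrees $j_0,\ldots,j_1$ with $j_0<j_1$, its differential is injective on $C^{j_0}$, and $d:C^j\to C^{j+1}$ has rank at least three for $j_0\leq j<j_1$.
Any complex becomes large after adding bars.

\begin{lemma}\label{lem_strict}
Every point of $\mc N(\Lambda)$ is obtained by reduction from a closed gallery in a large complex.
\end{lemma}

\begin{proof}
We first remove the cusps.
Open $\Lambda$ into a tangle, and use second Reidemeister moves to pull all left cusps to the top of the left end and all right cusps to the top of the right end.
Since the two ends agree, there are equally many left and right cusps of each degree, and we can arrange them in the same order.
Hence $\Lambda$ is isotopic to a link obtained from a closed braid by cuts.
Every simple sheaf extends backward across a cut, because for a cusp $\mc M(t)=\mc M(b)\times B\KK^\times$, so that $\mc M(t)\to\mc M(t)\times_{\mc M(b)}\mc M(t)$ is surjective on components.
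We may thus assume that $\Lambda$ is a braid.

A point of $\mc N(\Lambda)$ is now given by a gallery $V(0),\ldots,V(m)$ in a complex $C$, an automorphism $g$ of $C$ with $gV(m)=V(0)$, and a homotopy $h$ with
\[
1-g=dh+hd.
\]
Here $g$ closes up the sheaf $F$ over the circle and $h$ extends $F_\infty$ over the disk.
We will trade $g$ and $h$ for a motion of additional bars.

Let $A$ be the sum of $\Cone(1_C)$ and enough bars to make $C':=C\oplus A$ large.
Let $\iota:C\to A$ be the inclusion and $s$ its canonical null-homotopy.
There is a chain map $\kappa:A\to C$ with $\kappa s=-g^{-1}h$, and then $\kappa\iota=1-g^{-1}$.
Define quasi-isomorphisms $i_k:C\to C'$ and $p_k:C'\to C$ by
\[
i_0=(1,0),\quad i_1=(1,\iota),\quad i_2=(g,0),\qquad p_0=(1,0),\quad p_1=(g^{-1},\kappa).
\]
Then $i_0,i_1$ are sections of $p_0$, and $i_1,i_2$ are sections of $p_1$.
The sections $i_0,i_1$ are joined by the homotopy $(0,-s)$ with values in $\ker p_0$.
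The sections $i_1,i_2$ are joined by the homotopy $(h,s)$ with values in $\ker p_1$.

A \textit{bar flag} is the flag of an ordered decomposition of an acyclic complex into bars.
Start with the flag $i_0V(0)$, completed by a bar flag of $C'/i_0C=A$, and move it as follows.
\begin{enumerate}[1)]
\item Follow the gallery to $i_0V(m)$.
\item Move the bars to the bottom using $C'=i_0C\oplus\ker p_0$, and back to the top using $C'=i_1C\oplus\ker p_0$.
\item Do the same using $C'=i_1C\oplus\ker p_1$ and $C'=i_2C\oplus\ker p_1$.
\item The lower part of the flag is now $i_2V(m)=i_0V(0)$.
Restore the original bar flag of $A$ by exchanging bars with each other.
\end{enumerate}
To see that 4) is possible, note that the two bar flags differ by an automorphism of $A$.
By Gaussian elimination, this is a product of diagonal automorphisms, which fix the flag, and of elements $u=1+\theta$ where $\theta$ maps one bar to another.
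For such a $u$, reorder the bars so that the target of $\theta$ lies below its source.
The resulting flag is fixed by $u$, and we return along the image under $u$ of the reordering gallery.

We obtain a closed gallery in $C'$ whose type is the union of $\Lambda$ with thin pairs of parallel strands.
On each segment its sheaf is the direct sum of a sheaf along $\Lambda$ and a sheaf along the pairs.
Wherever the decomposition changes, one summand lies entirely below the other and that summand is unchanged.
The gluing map there is triangular, and its off-diagonal entry is canonically null-homotopic by Lemma~\ref{lem_stack}, since the bars are acyclic.
So the whole sheaf is a direct sum $F\oplus G$.
The resulting equivalence $F_\infty\to C'$ is given by $i_0,i_1,i_2$ and the two homotopies above.
Composing with $p_0$ shows that the extension of $F_\infty$ over the disk is the one given by $h$.

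Finally, cut each thin pair, shrink it along itself to a small unknot, and remove it.
The sheaf $G$ extends over this reduction because the differential within each pair is nonzero, and $F$ extends as a product.
Hence our gallery reduces to the given point.
\end{proof}

A \textbf{layered} link is a stack of braids $\beta^j$ such that all strands of $\beta^j$ have degree $j$ and $\beta^j$ lies above $\beta^{j+1}$.
A gallery of this type in $C$ is just a collection of galleries $\gamma^j$ of types $\beta^j$ in the vector spaces $C^j$, as compatibility with $d$ is automatic.

\begin{lemma}\label{lem_layer}
Every closed gallery in $C$ is obtained by reduction from a closed gallery in $C$ of layered type.
\end{lemma}

\begin{proof}
Translate the strands of degree $j$ by $-jc$ in the $z$-direction.
For large $c$ the link is layered.
Letting $c$ decrease to zero gives a link $W$ over the annulus, which is embedded because sheets of different degrees have different radial slopes.
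The sheaf of the gallery extends over $W$: translate its degree $j$ term in the same way.
The result is closed under $d$, since lowering a term enlarges it as a subsheaf of $C$.

For a generic front, the movie consists of isotopies and of births and deaths of pairs of crossings.
In each of the latter, the strand of larger degree rises relative to the other strand.
These are moves 2) and 3) of Lemma~\ref{lem_moves}, so $W$ is a reduction.
\end{proof}

\subsection{Testing the differential}
\label{subsec_probe}

Let $\Lambda$ consist of two horizontal circles, the upper of degree $j$ and the lower of degree $j+1$.
Consider the following links with boundary $\Lambda$, see Figure~\ref{fig_probe}.
The link $K_0$ consists of two horizontal disks.
In $K_1$ the lower disk has a bump which rises through the upper one.
The link $K_2$ is the union of $K_0$ and a standard sphere below it, whose upper sheet has degree $j+1$ and has a bump rising through both disks.

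\begin{figure}[ht]
\centering
\begin{tikzpicture}[thick,scale=.9]
\draw (-1.7,.3)--(1.7,.3); \draw (-1.7,0)--(1.7,0);
\node at (0,-1.4) {$K_0$};
\begin{scope}[xshift=4.8cm]
\draw (-1.7,.3)--(1.7,.3);
\draw (-1.7,0)--(-1,0) to[out=0,in=180] (0,.8) to[out=0,in=180] (1,0)--(1.7,0);
\node at (0,-1.4) {$K_1$};
\end{scope}
\begin{scope}[xshift=9.6cm]
\draw (-1.7,.3)--(1.7,.3); \draw (-1.7,0)--(1.7,0);
\draw (-1.5,-.5) to[out=0,in=180] (0,.8) to[out=0,in=180] (1.5,-.5);
\draw (-1.5,-.5) to[out=0,in=180] (0,-.9) to[out=0,in=180] (1.5,-.5);
\node at (0,-1.4) {$K_2$};
\end{scope}
\end{tikzpicture}
\caption{The three fronts are obtained by rotating these curves about their vertical axes.}
\label{fig_probe}
\end{figure}

A simple sheaf along $K_0$ is a complex $C=(\KK\xrightarrow{x}\KK)$.
Let $Z^0$ be the function on $\mc N(\Lambda)$ defined like $Z_{K_0}$, but counting only the sheaves with $x=0$.

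\begin{lemma}\label{lem_probe}
$Z^0=Z_{K_2}-Z_{K_1}-(q-1)^{-1}Z_{K_0}$.
\end{lemma}

\begin{proof}
We may take $j=0$.
Consider the components of $\mc N(\Lambda)$ on which the sheaf along $\Lambda$ is constant with value some $C$.
An extension of $C$ over the disk is a local system on $D/\partial D=S^2$.
The space of these is the discrete set $\Hom(H^1C,H^0C)$ of Postnikov invariants $y$.
Thus these components are described by pairs $(x,y)\in\KK^2$ with $xy=0$.
We claim that the three functions are supported there, with the following values.
\[
\begin{array}{c|ccc}
 & x\neq0 & y\neq0 & x=y=0\\ \hline
Z_{K_0} & 1&0&1\\
Z_{K_1} & 0&1&1\\
(q-1)Z_{K_2} & 1&q-1&2q-1
\end{array}
\]
The lemma follows from the table, whose first row is clear.

Suppose a sheet of degree one has a bump rising through some horizontal sheets, which carry a filtered complex $B$ in non-negative degrees.
Over the annulus containing the crossings, the sheaf is a direct sum.
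Over the inner disk it is given, by Lemma~\ref{lem_stack}, by a map $\KK[-1]\to B[1]$, and the gluing trivializes this map over the boundary.
Such maps form the space $\Omega^2\Map(\KK[-1],B[1])=H^0B$.
For $v\in H^0B$, the local system $E$ at $z\gg0$ has stalk $B\oplus\KK[-1]$ and, up to sign, Postnikov invariant
\[
(0,v):H^1B\oplus\KK\longrightarrow H^0B.
\]
For $K_1$ we have $B=\KK$, $x=0$, and $y=\pm v$.
This gives the second row.

For $K_2$ we have $B=C$.
The lower sheet of the sphere is attached by a map $E\to\KK[-1]$, that is, by a linear form $(\phi,\lambda)$ on $H^1C\oplus\KK$.
By Lemma~\ref{lem_moves} the sheaf extends over the cusp edge if and only if $\lambda\neq0$, and then it extends uniquely.
Normalizing $\lambda=1$ leaves a group $\KK^\times$ of symmetries of the sphere, so each pair $(v,\phi)$ has weight $(q-1)^{-1}$.
The invariant $y$ is the restriction of the Postnikov invariant of $E$ to $\ker(\phi,1)\cong H^1C$, so $y=\pm v\phi$.
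If $x\neq0$, there is exactly one pair $(v,\phi)$.
If $x=0$, the equation $y=\pm v\phi$ has $q-1$ solutions for $y\neq0$ and $2q-1$ solutions for $y=0$.
\end{proof}

\subsection{Networks}
\label{subsec_networks}

An $n$-\textbf{weave} is a graph in $D$ whose edges are labeled by simple reflections $s_i\in S_n$.
Its vertices are trivalent with three equal labels, four-valent for a commutation relation, or six-valent for a braid relation.
It defines a link with $n$ sheets, which we may place in any one degree.
A simple sheaf along this link is an $n$-dimensional vector space together with a flag for each region of the weave, such that the flags on the two sides of an edge labeled $s_i$ differ exactly in the $i$-th step~\cite{tz}, \cite[Section 5]{cz}.
The next lemma is a version of the decomposition of braid varieties by weaves in~\cite{cggs}.

\begin{lemma}\label{lem_weave}
For every word $\beta$ in the $s_i$ there is a finite list of weaves with boundary $\beta$, independent of $\KK$, such that each closed gallery of type $\beta$ extends over exactly one of them, and in exactly one way.
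\end{lemma}

\begin{proof}
We use induction on the length.
For the empty word take the empty weave.
A nonempty reduced word has no closed galleries.
Any other word can be changed by commutation and braid moves into one containing $s_is_i$, and galleries extend uniquely across the corresponding vertices.
The flags before and after $s_is_i$ are either equal or differ exactly in the $i$-th step.
In the first case join the two edges, and in the second case merge them at a trivalent vertex.
Both operations shorten the word.
\end{proof}

Now fix a layered link $\Lambda$ over $\partial D$ whose layer $\beta^j$ has $n_j$ strands.
Put $C^j=\KK^{n_j}$ and $G=\prod_jGL(C^j)$.
Let $\mc E$ be the finite set of pairs $(d,\gamma)$, where $d$ is a differential on $C=\bigoplus C^j$ and $\gamma=(\gamma^j)$ is a closed gallery of type $\Lambda$.
The group $G\rtimes\Gamma$ acts on $\mc E$, and there is a natural map $\pi:\mc E/\!\!/G\to\mc N(\Lambda)$.

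A \textbf{network} consists of the following data.
\begin{enumerate}[1)]
\item
For each $j$, a finite graph embedded in $D$, called the $j$-th layer.
Its vertices are to be labeled by flags in $C^j$, and each edge carries a condition on the relative position of the flags at its ends.
The graph contains $\partial D$ as a cycle, whose edges prescribe the letters of $\beta^j$.
(If $\beta^j$ has no crossings, this cycle is one loop without condition.)
\item
A finite set of \textbf{probes}.
A probe joins a vertex of layer $j$ to a vertex of layer $j+1$ and imposes on their flags $V,V'$ either the condition $dV_1\subset V'_{n_{j+1}-1}$ or its negation.
Probes are not subject to any planarity requirement.
\end{enumerate}
The \textbf{value} of a network is the function on $\mc E$ which counts the labelings that satisfy all conditions and restrict to $\gamma$ on the boundary.
It is invariant under $G\rtimes\Gamma$.

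\begin{prop}\label{prop_network}
If $f$ is the value of a network, then $\pi_!f$ is a linear combination of functions $Z_K$.
The links do not depend on $\KK$, and the coefficients are fixed integer polynomials in $(q-1)^{-1}$.
\end{prop}

\begin{proof}
Add edges without conditions to make each graph connected, so that its faces are disks.
By linearity we may then assume that every edge prescribes a single relative position $w$ and that no probe is negated.

Thicken the graphs.
Across each thickened edge draw weave lines spelling a reduced word for $w$.
Two flags are joined by a gallery of this type if and only if their relative position is $w$, and the gallery is then unique.
Fill each face with the sum of the weaves in Lemma~\ref{lem_weave}.
For each $j$ this gives a list of weaves whose flag labelings, taken together, correspond bijectively to the labelings of the $j$-th layer.

Choose one weave from each list and stack them in the order of the layers.
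By Lemma~\ref{lem_stack}, attaching the $j$-th weave to those below it amounts to choosing a point of
\[
\Map(C^j[-j],C^{>j}[1])=\Hom(C^j,\ker d|_{C^{j+1}}).
\]
So the space of simple sheaves along the stack is the quotient by $G$ of the set of differentials and labelings.

It remains to impose the probes.
Diffeomorphisms of $D$ fixing the boundary act transitively on tuples of distinct interior points.
Applying them to the weaves in the order of increasing $j$, we can find disjoint small disks, one for each probe, which lie in the regions of both of its vertices and meet no weave line.
Over such a disk the lowest sheet of layer $j$ is adjacent to the highest sheet of layer $j+1$.
These two sheets form a copy of $K_0$, for which $x$ is the map $V_1\to C^{j+1}/V'_{n_{j+1}-1}$ induced by $d$.
Replace this copy by the combination in Lemma~\ref{lem_probe}.
By Lemma~\ref{lem_subst} the effect is to count only the sheaves with $x=0$.
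\end{proof}

\subsection{Removing planarity}
\label{subsec_crossing}

Fix a differential $d$ which makes $C$ large.
We use projective language, so that points and lines are subspaces of dimension one and two.
A vertex can stand for a point, a line, or a hyperplane, if the conditions at that vertex involve only the corresponding step of its flag.

A \textbf{crossover} is a piece of a network with four terminal vertices $a,b,a',b'$, in this cyclic order in one layer, whose conditions force $a=a'$ and $b=b'$.
We require that its vertices in other layers form trees, which can be placed in any face there.
It is \textbf{valid} for those values of $(a,b)$ for which it has a labeling.
Devices of this kind are familiar from planar satisfiability problems~\cite{lichtenstein}.

\begin{lemma}\label{lem_crossover}
In every layer there is a crossover for two flags which is valid for all values.
\end{lemma}

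\begin{proof}
Write $n$ for the dimension of the layer under consideration.
To a point $o$ we may attach a flag $V$ with $V_1=o$, and to this flag hyperplanes $H_1,\ldots,H_{n-1}$ with $V_i\subset H_i$ and $V_{i+1}\not\subset H_i$.
The possible labelings of the $H_i$ are exactly the tuples of hyperplanes whose intersection is $o$.
We call this tree a \textit{fan} at $o$.

If $v$ is a point in the preceding layer, then $o=dv$ can be imposed by a fan at $o$, the probes $dv\subset H_i$, and a negated probe from $v$ to a new isolated hyperplane.
This does not affect planarity.

We first construct a crossover for two points which is always valid.
In layer $j_0$, join $b$ to $b'$ by an edge and impose $da=o=da'$ for a new point $o$ of the next layer.
This works because $d$ is injective there.

In any other layer the image $B$ of $d$ has dimension at least three.
Figure~\ref{fig_crossover} shows a crossover for a point $a$ and a hyperplane $H$.
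Along the vertical path all flags have the same hyperplane, and $x_1,x_2$ are the points of the two inner flags.
On the left there are lines $l_1,l_2$ and points $o_1,o_2$ with
\[
l_1\neq l_2,\qquad a,x_k,o_k\subset l_k,\qquad o_k\neq x_k,
\]
and the right side is the mirror image.
We also impose $o_k=dv_k=o_k'$ for new points $v_1,v_2$ of the preceding layer.
Then $l_k=o_k+x_k=l_k'$, and so $a=l_1\cap l_2=a'$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[every node/.style={inner sep=2pt},scale=.9]
\node (N) at (0,1.9) {$H$}; \node (S) at (0,-1.9) {$H'$};
\node (x1) at (0,.6) {$x_1$}; \node (x2) at (0,-.6) {$x_2$};
\node (l1) at (-2,.6) {$l_1$}; \node (l2) at (-2,-.6) {$l_2$};
\node (m1) at (2,.6) {$l_1'$}; \node (m2) at (2,-.6) {$l_2'$};
\node (o1) at (-1.1,1.4) {$o_1$}; \node (o2) at (-1.1,-1.4) {$o_2$};
\node (r1) at (1.1,1.4) {$o_1'$}; \node (r2) at (1.1,-1.4) {$o_2'$};
\node (a) at (-3.4,0) {$a$}; \node (b) at (3.4,0) {$a'$};
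\draw (N)--(x1)--(x2)--(S);
\draw (a)--(l1)--(l2)--(a); \draw (b)--(m1)--(m2)--(b);
\draw (l1)--(o1)--(x1)--(l1); \draw (l2)--(o2)--(x2)--(l2);
\draw (m1)--(r1)--(x1)--(m1); \draw (m2)--(r2)--(x2)--(m2);
\end{tikzpicture}
\caption{A point passes a hyperplane by means of its projections from two centers.}
\label{fig_crossover}
\end{figure}

This crossover is valid whenever $B\not\subset H$.
Indeed, the points of $B$ outside $H$ span $B$, so we can choose $o_1,o_2$ among them with $a,o_1,o_2$ independent.
Then put $l_k=a+o_k$ and $x_k=l_k\cap H$.

To cross a point $a$ with a point $b$, attach a fan at $b$, carry its hyperplanes across $a$ one at a time, and require $b'$ to lie on all of them.
This is always valid, because the linear forms which vanish on $b$ but not on $B$ span the annihilator of $b$.

Finally, a flag $V$ is determined by any points $a_1,\ldots,a_n$ with $a_i\subset V_i$ and $a_i\not\subset V_{i-1}$.
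Replace each of the two flags by such a tuple and use a grid of crossovers for points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_disk}]
By Lemmas~\ref{lem_strict} and~\ref{lem_layer} it suffices to treat the image of a pair $(d,\gamma)\in\mc E$ for which $(C,d)$ is large.
By Proposition~\ref{prop_network} it suffices to show that the characteristic function of its $G\rtimes\Gamma$-orbit is a combination of values of networks.

Consider two isolated vertices in layers $j$ and $j+1$ joined by a negated probe.
The number of their labelings is a strictly increasing function of the rank of the differential on $C^j$, and adding them to a network multiplies its value by this number.
By polynomial interpolation we may therefore multiply values by any function of the ranks.
Since the ranks determine the $G$-orbit of a differential, we need only consider pairs of the form $(d,\gamma')$.

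Take one vertex for every flag in every $C^j$.
Join any two vertices of the same layer by an edge prescribing the relative position of the corresponding flags.
Join any two vertices of consecutive layers by the probe, negated or not, which the corresponding flags satisfy.
Join each boundary vertex, by an edge prescribing equality, to the vertex of the flag which $\gamma$ assigns to it.
Draw these graphs in $D$ with transverse double points and replace each double point by the crossover of Lemma~\ref{lem_crossover}.
Let $f$ be the value of the resulting network.
Then $f(d,\gamma)>0$.

Suppose $f(d,\gamma')>0$.
A labeling gives, for each $j$, a self-map of the set of flags in $C^j$ which preserves relative positions and takes $\gamma^j$ to $\gamma'^j$.
This map is injective, hence bijective, and so comes from an automorphism of the lattice of subspaces.
Since $n_j\geq3$, the fundamental theorem of projective geometry shows that it is induced by a semilinear automorphism $g_j$ of $C^j$.

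The probes show that $dg_j(v)$ and $g_{j+1}d(v)$ span the same subspace for every $v\in C^j$.
Two semilinear maps of rank at least two with this property are proportional, because a semilinear automorphism which fixes all points of a projective space of positive dimension is a scalar.
Hence all the $g_j$ belong to the same element of $\Gamma$, and after rescaling them successively they commute with $d$.
Thus $(d,\gamma')$ lies in the orbit of $(d,\gamma)$.
As $f$ is invariant, it is a positive constant on this orbit.
\end{proof}

\section{Gluing}
\label{sec_gluing}

We now prove the following form of the main theorem.

\begin{theorem}\label{thm_gluing}
For every compact surface $S$ and link $\Lambda$ over $\partial S$, the map
\[
\oZ:\Skein(S,\Lambda)\longrightarrow\Fun(\oN(S,\Lambda))
\]
is an isomorphism.
\end{theorem}

We cut $S$ along a curve and express the skein module as a trace, following the usual pattern for skein theories~\cite{mw}.
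For the trace to give all functions, the links over the curve must realize enough representations.
We check this in the first subsection and carry out the cutting in the second.

\subsection{Sheaves without automorphisms}

\begin{lemma}\label{lem_rigid}
Let $I$ be an interval or a circle and $a$ a link over $\partial I$.
For every component of $\oN(I,a)$ there is a link $T$ over $I$ with boundary $a$ such that some simply connected component of $\oM(T)$ maps to it.
\end{lemma}

\begin{proof}
Let $T^\circ$ be a layered tangle.
As in the proof of Proposition~\ref{prop_network}, $\mc M(T^\circ)$ is the groupoid of complexes with galleries of the given types.
So the fundamental group of $\oM(T^\circ)$ at a point is the group of semilinear chain automorphisms preserving the galleries, modulo scalars.
Suppose the complex is large and each gallery $\gamma^j$ visits every flag in $C^j$.
Then such an automorphism is a scalar on each $C^j$, and these scalars agree because the differentials are nonzero.
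The fundamental group is therefore trivial.

Let $I$ be an interval.
A point of $\oN(I,a)$ is given by two complexes with flags and a quasi-isomorphism between them.
After adding bars at the top of both flags, we can identify them with a single large complex so that the quasi-isomorphism is homotopic to the identity.
Starting from each end, create these bars by cusps and then sort the strands by degree.
The sorting is possible because a two-dimensional subquotient whose upper step has the larger degree has zero differential.
Join the two sorted flags by galleries which visit all flags.
This defines a tangle $T$ with a sheaf, and its middle part $T^\circ$ is layered.
Every cusp and crossing outside $T^\circ$ has its dominant end facing $T^\circ$.
By Lemma~\ref{lem_moves}, the map $\oM(T)\to\oM(T^\circ)$ is an embedding, which proves the claim.

Let $I$ be a circle.
A point of $\oX(I)$ is given by an element $\tau\in\Gamma$ and a $\tau$-semilinear automorphism $g$ of a graded vector space.
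Add bars, and extend $g$ over them, to get a large complex.
In each degree choose a gallery from some flag $V$ to $gV$ which visits all flags.
Let $T^\circ$ be the resulting layered tangle and $T$ its closure, with the sheaf glued by $g$.
The nonempty fibers of $\oM(T)\to\oM(T^\circ)$ are loop spaces of $\oM(b)$, where $b$ is an end of $T^\circ$.
They are discrete, because $\mc M(b)$ is a groupoid and the scalars inject into its automorphism groups.
So the map is injective on fundamental groups.
\end{proof}

\subsection{Cutting along a curve}

\begin{prop}\label{prop_cut}
Let $S'$ be obtained by cutting $S$ along a properly embedded arc or a two-sided circle $I$.
If Theorem~\ref{thm_gluing} holds for $S'$ and for $I\times[0,1]$, with all boundary links, then it holds for $S$.
\end{prop}

\begin{proof}
After an isotopy, $\Lambda$ is horizontal near $\partial I$, so the corners created by cutting can be smoothed.
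Let $a$ be the restriction of $\Lambda$ to $\partial I$.
The links $T$ over $I$ with boundary $a$ are the objects of a linear category $\mc A$, whose morphisms are the skein modules of $I\times[0,1]$.
Let $P(T,T')$ be the skein module of $S'$ with $T$ and $T'$ over the two copies of $I$ and $\Lambda$ over the rest of the boundary.
This is an $\mc A$-bimodule.
Gluing gives a map
\begin{equation}\label{glue}
\mathrm{Tr}(P):=\Big(\bigoplus_TP(T,T)\Big)\Big/(fp-pf)\longrightarrow\Skein(S,\Lambda),
\end{equation}
where $f$ runs over the morphisms of $\mc A$.
It is well defined because $fp$ and $pf$ glue to isotopic links.
It is surjective because every link can be made a product near $I$.
It suffices to show that its composition with $\oZ$ is an isomorphism.

Put $\mc B:=\oN(I,a)$.
Choose a point $b$ in each component and let $G_b:=\pi_1(\mc B,b)$, a finite group.
Let $Q_{T,b}$ be the space of functions on the fiber of $\oM(T)\to\mc B$ over $b$.
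It is a representation of $G_b$, and the weights of the fiber give it an invariant inner product.
The theorem for $I\times[0,1]$ says that
\[
\mc A(T,T')=\Fun\big(\oM(T)\times_{\mc B}\oM(T')\big)=\bigoplus_b(Q_{T,b}\otimes Q_{T',b})^{G_b}=\bigoplus_b\Hom_{G_b}(Q_{T,b},Q_{T',b}).
\]
Gluing sheaves along $T$ amounts to summing over the fiber of $\oM(T)\to\mc B$, that is, to contracting with the inner product.
So $\mc A$ is a full subcategory of $\bigoplus_b\mathrm{Rep}_\QQ(G_b)$.
A simply connected component of $\oM(T)$ contributes a free orbit to the set of components of the fiber.
By Lemma~\ref{lem_rigid}, each regular representation $\QQ G_b$ is therefore a summand of an object of $\mc A$.

Let $\mc R$ be the space of twisted local systems on $S'$ together with a compatible simple sheaf along the cut link $\Lambda$.
The two copies of $I$ give two maps $\mc R\to\mc B$, whose equalizer is $\oN(S,\Lambda)$.
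Let $N_{b,b'}$ be the space of finitely supported functions on the fiber of $\mc R\to\mc B\times\mc B$ over $(b,b')$.
By the theorem for $S'$,
\[
P(T,T')=\Fun\big(\oM(T)\times_{\mc B}\mc R\times_{\mc B}\oM(T')\big)=\bigoplus_{b,b'}\big(Q_{T,b}\otimes N_{b,b'}\otimes Q_{T',b'}\big)^{G_b\times G_{b'}}.
\]
On the other hand, $\Fun(\oN(S,\Lambda))=\bigoplus_b(N_{b,b})^{G_b}$ for the diagonal actions.
In these terms, the composition of~\eqref{glue} with $\oZ$ contracts the two factors $Q_{T,b}$ in the summands with $b=b'$.

The space $\mathrm{Tr}(P)$ does not change when $\mc A$ is completed under direct sums and summands, so it can be computed from the objects $\QQ G_b$ alone.
This gives $\mathrm{Tr}(P)=\bigoplus_b(N_{b,b})_{G_b}$, and the contraction becomes the norm map from coinvariants to invariants.
Over $\QQ$ this is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_gluing}]
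For a disk, injectivity holds by the definition of the local relations, and surjectivity is Theorem~\ref{thm_disk} together with~\eqref{twisted_disk}.
Both sides turn disjoint unions into tensor products.
Cutting along arcs, Proposition~\ref{prop_cut} gives the theorem for all connected surfaces with nonempty boundary, including the annulus.
A closed surface can then be cut along a small circle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
For closed $S$, the space $\oN(S,\emptyset)=\oX(S)$ fibers over the space of twists, and the fiber over $\alpha$ is the space of objects of $\Loc^\alpha(S)$.
So a function on $\oX(S)$ is a collection of $\Aut(\alpha)$-invariant functions on these fibers.
Multiplication by the weights $\mu(E)$ identifies such functions with invariant elements of the Hall algebras, and takes $\oZ_L$ to $(\Phi_\alpha(L))_\alpha$.
The map is thus bijective by Theorem~\ref{thm_gluing} and multiplicative by Proposition~\ref{prop_hom}.
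For $\KK=\FF_2$ the $2$-group $\mc G$ is trivial, which gives 1).
Claims 2) and 3) are immediate.
\end{proof}

\begin{example}
Let $L_i$ be the link over $S^2$ obtained by extending $K_i$ by two horizontal sheets.
By Lemma~\ref{lem_probe}, the combination $qL_0+(q-1)(L_1-L_2)$ counts, with a factor $q-1$, the sheaves along $L_0$ with $x\neq0$.
For the trivial twist there is one such sheaf, with automorphism group $\KK^\times$.
For a nontrivial gerbe there is none.
Hence the relation
\[
qL_0+(q-1)(L_1-L_2)=\emptyset
\]
holds in $\Hall(\Loc(S^2))$, but for $q>2$ it does not follow from local relations.
\end{example}

\section{Limits of the skein description}
\label{sec_limits}

This section has two independent parts.
In the first we let the field vary, and in the second we raise the dimension.

\subsection{Dependence on the field}

The following argument is modeled on the universality theorems of Mn\"ev~\cite{mnev} and Belkale--Brosnan~\cite{bb}.

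\begin{proof}[Proof of Theorem~\ref{thm_universal}]
Take two layers $C^0,C^1$ of dimension three with trivial braids.
Close up the boundary link by three nested circles of cusps, so that every link over $D$ with this boundary becomes a closed surface in $J^1\RR^2=\RR^5$.
By Lemma~\ref{lem_moves}, the closure selects a union of components of $\mc E/\!\!/G$ equivalent to $(B\KK^\times)^3$, and on these $d$ is invertible.

Consider a network with $m$ isolated interior vertices, standing for points in layer $0$ and for lines in layer $1$, and any probes between them.
For invertible $d$ its value is $(q+1)^mN(q)$, where $N(q)$ counts the configurations of points and lines in $\PP^2(\FF_q)$ with the prescribed incidences and non-incidences.
Pairs not joined by a probe are unconstrained.
By Proposition~\ref{prop_network}, the number $(q-1)^{-3}(q+1)^mN(q)$ is a fixed combination of counts $|\mc M(L_i)|_q$ with coefficients in $\ZZ[(q-1)^{-1}]$.

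By stratifying $X$ we may assume that it is affine, and by adding variables that its equations have the forms $c=a+b$, $c=ab$, and $c=1$.
We encode these by von Staudt's constructions.
Four points in general position fix affine coordinates, and a variable $a$ is a finite point $(a,a)$ of the diagonal.
The line of slope one through $(0,b)$ meets the vertical line through $(a,a)$ in $(a,a+b)$.
The line through $(0,0)$ and $(1,b)$ meets it in $(a,ab)$.
An equation says that $(c,c)$ lies on the horizontal line through one of these points or through $(1,1)$.
Over any field and for all values of the variables, each auxiliary element is the join of two distinct points or the intersection of two distinct lines, so it is uniquely determined.
Hence $N(q)=|PGL_3(\FF_q)|\cdot|X(\FF_q)|$.
Both $t+1$ and the order $t^3(t^2-1)(t^3-1)$ of $PGL_3$ are units in the ring of the theorem.
\end{proof}

\subsection{Threefolds}

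Let $q$ and $\ell$ be as in Theorem~\ref{thm_three}, and let $L$ be a generic link over a closed connected threefold $M$.
The projection $p:L\to M$ has finite fibers.
For $R=\ZZ$ or $\KK$, let $\mu sh_R$ be the Kashiwara--Schapira sheaf of categories on $L$, with perfect microstalks.
We use two facts about it.
First, it is locally constant with stalk $\mathrm{Perf}(R)$, see~\cite{guillermou,jt}.
Second, at a point of $M\times\RR$, the category of germs of sheaves with perfect stalks and singular support in $L$, modulo constant sheaves, is the product of the stalks of $\mu sh_R$ at the points of $L$ over it.
This follows from the refined microlocal cut-off lemma~\cite[Proposition 5.2.3]{ks}, see~\cite[Section 3]{cl}.

\begin{lemma}\label{lem_k}
For $F\in\mc M(L)$, the class of $F_\infty$ in the generalized cohomology group $K(\KK)_{(\ell)}^0(M)$ is pulled back from a point.
\end{lemma}

\begin{proof}
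Let $\mc C_R$ be the sheaf of categories on $M$ whose sections over $U$ are the sheaves on $U\times\RR$ with perfect stalks and singular support in $L$ which vanish for $z\ll0$.
For a sheaf of categories, write $\mc K$ for the sheafification of its $\ell$-localized $K$-theory spectrum.
Microlocalization and restriction to $z\gg0$ give maps of sheaves of spectra on $M$, natural in $R$,
\[
p_*\mc K(\mu sh_R)\longleftarrow\mc K(\mc C_R)\longrightarrow K(R)_{(\ell)},
\]
where the last sheaf is constant.
By the proof of Lemma~\ref{lem_stack}, a stalk of $\mc C_R$ has a semiorthogonal decomposition indexed by the points of the front over the given point.
Each piece consists of the germs which vanish below the front, and is thus equivalent to germs modulo constant sheaves.
By additivity of $K$-theory, the left map is an equivalence.

Let $\mc P_R\subset\mu sh_R$ be the sheaf of groupoids of objects with microstalk $R$ in the degree given by the grading.
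Its stalk is $BR^\times$.
Since $\ell$ divides neither $2$ nor $q-1$, the map $\Sigma^\infty_+\mc P_\ZZ\to\Sigma^\infty_+\mc P_\KK$ is an $\ell$-local equivalence.
The sheaf $F$ gives a section of $\mc P_\KK$, so the associated section of $\mc K(\mu sh_\KK)$ lifts to $\mc K(\mu sh_\ZZ)$.
Hence the class of $F_\infty$ comes from $K(\ZZ)^0_{(\ell)}(M)$.
This group is $\ZZ_{(\ell)}$, because $K_1(\ZZ)$, $K_2(\ZZ)$, $K_3(\ZZ)$ have orders $2$, $2$, $48$~\cite{ls}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_three}]
Let $M=S^3/(\ZZ/\ell)$ and let $E$ be the local system given by $\ZZ/\ell\subset\FF_{q^2}^\times\subset GL_2(\KK)$.
Its Brauer lift~\cite{quillen} is $\chi\oplus\chi^{-1}$ for a faithful character $\chi$, and the second Chern class of this generates $H^4(\ZZ/\ell;\ZZ)$.
So $H_3(\ZZ/\ell)\to H_3(GL(\KK))$ is injective.
Since the fundamental class of $M$ generates $H_3(\ZZ/\ell)$, the map $M\to BGL(\KK)^+$ is not null-homotopic after localization at $\ell$.
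By Lemma~\ref{lem_k}, $[E]$ occurs in no $\Phi(L)$.
This proves the first claim.

For the second claim we first find a simple sheaf over $S^2$ which does not \textit{bound}, meaning that it extends along no link over the ball.
By Lemma~\ref{lem_rigid} and Theorem~\ref{thm_disk}, applied to the cores of the handles of index one and two, $E$ is realized by a simple sheaf over the complement of a ball in $M$.
Its restriction $F$ to the boundary sphere does not bound.

Let $F'$ be a simple sheaf along two horizontal spheres with $F'_\infty=F_\infty$.
Placing it above $F$, put $G:=\Cone(F'\to F)$, so that $G_\infty=0$.
We claim that $F$ is connected to $F'\oplus G$ by a simple sheaf over $S^2\times[0,1]$.
Use Lemma~\ref{lem_rigid} to create $\Cone(1_{F'})$ above $F$.
This gives a stack of $F$, $F'$, $F'[1]$, with the last term attached by $(0,1):F'\to F\oplus F'$.
By Lemma~\ref{lem_stack}, an automorphism of $F\oplus F'$ changes this map to $(1,1)$.
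Translate $F'$ downward past $F$, and use a second automorphism to change the map to $(1,0)$.
This proves the claim, and since $F'$ bounds, $G$ does not.

By Lemma~\ref{lem_rigid} again, there is a tangle with a sheaf which joins the restriction of $G$ over a point to the empty link.
Insert this tangle radially around the point.
This modification extends over $S^2\times[0,1]$, so we may assume that the link $L$ of $G$ lies over a disk in $S^2$.

Now consider $L\times S^1$ over $S^2\times S^1$.
It lies over a solid torus, on which every twist is trivial because $q$ is prime.
Hence $\Phi_\alpha(L\times S^1)=c\,[0]$ with $c$ independent of $\alpha$, and $L\times S^1-c\,\emptyset$ lies in the kernel.

To see that this element is nonzero, let $\lambda(L')$ be the homotopy cardinality of the space of simple sheaves along $L'$ whose restriction to $S^2\times\{\mathrm{pt}\}$ does not bound.
Any isotopic sphere gives the same condition, since suitable lifts of the two spheres to $S^2\times\RR$ cobound a product.
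In particular the sphere can be chosen to avoid any given ball.
By Lemma~\ref{lem_subst}, $\lambda$ vanishes on local relations.
It is also an isotopy invariant, as every isotopy is a composition of isotopies supported over balls.
So $\lambda$ is defined on $\Skein(S^2\times S^1)$, and $\lambda(L\times S^1)>0=\lambda(\emptyset)$.
\end{proof}

\end{document}
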